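\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,a4wide,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Kb}{\overline{K}}
\newcommand{\Fb}{\overline{\mathbb{F}}_\ell}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\GSp}{GSp}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Mat}{Mat}
\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\Ad}{Ad}

\title{Open image theorems with polynomial bounds for abelian varieties with trivial endomorphism ring}
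\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Consider a $g$-dimensional abelian variety $A$ over a number field $K$ whose $\ell$-adic Galois image is $\GSp_{2g}(\Z_\ell)$ for almost all $\ell$. We prove that this image contains $\Sp_{2g}(\Z_\ell)$ whenever $\ell>c(g)\left([K:\Q]^2\max(1,h(A))\right)^{128g}$, where $h(A)$ is the stable Faltings height. The bound involves no auxiliary place, conductor or discriminant. For principally polarised $A$ we also bound the index of the adelic image by a polynomial in $[K:\Q]$ and $h(A)$. The proofs use the recent zero-free half-plane for Dedekind zeta functions.
\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
Fix a number field $K$ and an abelian variety $A/K$ of dimension $g\ge2$ with $\End_{\Kb}(A)=\Z$. For each prime $\ell$ we have representations
\[
\rho_{\ell^\infty}:\Gal(\Kb/K)\to\operatorname{Aut}T_\ell A,\qquad \rho_\ell:\Gal(\Kb/K)\to\operatorname{Aut}A[\ell],
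\]
with images $G_{\ell^\infty}$ and $G_\ell$. Typically $G_{\ell^\infty}=\GSp_{2g}(\Z_\ell)$ from some prime onwards, and one would like to know from which. For elliptic curves, Masser and W\"ustholz \cite{MW} gave a threshold that is polynomial in the degree of $K$ and the height of the curve. We prove a bound of this shape in every dimension.

\begin{definition}
We say that $A/K$ has \textbf{big monodromy} if $\End_{\Kb}(A)=\Z$ and $G_\ell\supseteq\Sp_{2g}(\F_\ell)$ for all but finitely many $\ell$. With $h(A)$ the stable Faltings height, we put
\[
M(A/K)=[K:\Q]^2\max(1,h(A)).
\]
\end{definition}

\begin{theorem}[see Theorem \ref{thm:precise}]\label{thm:main}
For each $g\ge2$ there is a constant $c(g)$ with the following property. Let $A/K$ be a $g$-dimensional abelian variety with big monodromy, and let $\ell$ be a prime with
\[
\ell>c(g)\,M(A/K)^{128g}.
\]
Then $G_{\ell^\infty}\supseteq\Sp_{2g}(\Z_\ell)$. If moreover $\ell$ is unramified in $K$, then $G_{\ell^\infty}=\GSp_{2g}(\Z_\ell)$. For all sufficiently large $g$, the exponent $128g$ can be replaced by $12g$.
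\end{theorem}

We also control the image at the remaining primes.

\begin{theorem}\label{thm:adelic}
For each $g\ge2$ there are constants $c'(g)$ and $\kappa'(g)$ with the following property. If $A/K$ is principally polarised of dimension $g$ and has big monodromy, then the image of $\Gal(\Kb/K)$ in $\GSp_{2g}(\widehat\Z)$ has index at most $c'(g)\,M(A/K)^{\kappa'(g)}$.
\end{theorem}

Big monodromy is necessary for either conclusion. It is equivalent to the hypotheses of Bisatt and Lombardo \cite[Theorem 1.2]{BL}: that $\End_{\Kb}(A)=\Z$, and that the Frobenius polynomial at some place $v$ of good reduction has Galois group $(\Z/2\Z)\wr\operatorname{Sym}_g$ (see \cite[\S1]{BL}). By theorems of Serre \cite{Se86} and Pink \cite{Pink}, it follows from $\End_{\Kb}(A)=\Z$ unless $2g$ has the form $(2n)^k$ with $k\ge3$ odd, or $\binom{2n}{n}$ with $n\ge3$ odd.

\begin{corollary}
If $2g$ has neither of these forms, for instance if $g$ is odd or $g\in\{2,6\}$, then Theorems \ref{thm:main} and \ref{thm:adelic} hold with big monodromy replaced by $\End_{\Kb}(A)=\Z$.
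\end{corollary}

We now compare these statements with earlier work. Write $q_v$ for the norm of a place $v$ as above. The threshold of \cite{BL} is the maximum of
\[
\left(2q_v^{4(\log_2(2g)\sqrt[3]{2g}+1)}\right)^{2^g g!}
\]
and an explicit multiple of $([K:\Q]\max(1,h(A),\log[K:\Q]))^{2g^2}$. Zywina \cite{Zy} treats arbitrary abelian varieties. His threshold is polynomial in $[K:\Q]$, $h(A)$ and $q_v$, with an unspecified exponent. Under GRH he replaces $q_v$ by $\log D$, where $D$ is the product of the primes that ramify in $K$ or lie below a place of bad reduction. Neither $q_v$ nor $D$ is bounded in terms of $[K:\Q]$ and $h(A)$, as quadratic twists show. Results without an auxiliary place of good reduction were known for abelian surfaces that are semistable above $\ell$ \cite{Lo16}, and for varieties with a place of toric rank one \cite{Hall}. The analogue of Theorem \ref{thm:adelic} for elliptic curves is due to Lombardo \cite{Lo15}.

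\begin{remark}
Both theorems rely on the zero-free half-plane for Dedekind zeta functions (Theorem \ref{thm:qrh}), whose proofs are at present preprints. It is used only in Lemma \ref{lem:cheb}. Any zero-free half-plane $\Re s>\Theta$ with $1/2\le\Theta<1$ gives Theorem \ref{thm:adelic}, and gives Theorem \ref{thm:main} with exponent $16g/(1-\Theta)$. Substituting it for GRH in \cite{Zy} would leave the dependence on $D$ and the unspecified exponent, and would say nothing about small primes. Unlike \cite{BL}, we do not compute the constant $c(g)$.
\end{remark}

The paper is organised as follows. After the preliminaries of \S\ref{sec:prelim}, we show in \S\ref{sec:groups} that a small image $G_\ell$ has a subgroup of bounded index which is either geometrically reducible or has eigenvalues of a special shape. These two possibilities are treated in \S\ref{sec:red} and \S\ref{sec:tensor}. In \S\ref{sec:descent} we descend $A$ to a field whose discriminant is controlled by $M(A/K)$. The two theorems are proved in \S\ref{sec:proof} and \S\ref{sec:adelic}, and \S\ref{sec:ex} gives smaller exponents for $g=2,3$.

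Several of the techniques are borrowed. Section \ref{sec:red} uses the canonical period of Gaudron and R\'emond \cite{GR23}. Relations between Frobenius eigenvalues were used by Serre \cite{Se86} and in \cite{BL}, and the application of Chebotarev's theorem at a small non-exceptional prime follows \cite{Zy}. The exponent linear in $g$ comes from \S\ref{sec:tensor}. There we replace individual multiplicative relations by one polynomial that vanishes to high order on the locus of special characteristic polynomials. Its value at a Frobenius element is divisible by a high power of $\ell$, and for a suitable $v$ this lowers the exponent of $q_v$ to $16g$.

\section{Preliminaries}\label{sec:prelim}
Throughout, $A/K$ has dimension $g\ge2$ and $\End_{\Kb}(A)=\Z$. Constants implied by $\ll$ and $O(\cdot)$ depend only on $g$, on the number $\Theta$ fixed in \S\ref{sec:cheb}, and on $\eps$ where it appears. We write $\Delta_K$ for the absolute value of the discriminant of $K$, and $\nu$ for the multiplier on $\GSp_{2g}$. We also put
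\[
H(A/K)=[K:\Q]\max(1,h(A),\log[K:\Q])\le M(A/K).
\]

\subsection{The period theorem and the Weil pairing}
We need the following case of the period theorem of Masser and W\"ustholz, in the sharpened form due to Gaudron and R\'emond.

\begin{theorem}[{\cite[Th\'eor\`emes 1.1 and 1.2]{GR14}}]\label{thm:period}
Let $B$ be an abelian variety of dimension $n$ over a number field $K\subset\C$, with an ample line bundle $\mathcal L$. Let $\omega$ be a period of $B_\C$ that is not tangent to any proper abelian subvariety. Then
\[
h^0(B,\mathcal L)^{1/n}\le c_0(n)\,[K:\Q]\,\|\omega\|_{\mathcal L}^2\,\max\left(1,h(B),\log h^0(B,\mathcal L)\right),
\]
where $\|\cdot\|_{\mathcal L}$ is the norm given by the Riemann form and $c_0(n)$ depends only on $n$.
\end{theorem}

The group $\operatorname{Hom}_{\Kb}(A,A^\vee)$ is generated by a unique polarisation $\varphi$, which is defined over $K$. By \cite[Th\'eor\`eme 1.9]{GR23} we have $\deg\varphi\ll H(A/K)^{2g^2}$. For $\ell\nmid\deg\varphi$, the Weil pairing gives $G_{\ell^\infty}\subseteq\GSp_{2g}(\Z_\ell)$, with multiplier the cyclotomic character. We call $\ell$ \textbf{exceptional} if $\ell\mid\deg\varphi$ or $G_\ell\not\supseteq\Sp_{2g}(\F_\ell)$.

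\begin{lemma}\label{lem:lift}
Let $\ell\ge5$. A closed subgroup of $\Sp_{2g}(\Z_\ell)$ that surjects onto $\Sp_{2g}(\F_\ell)$ is the whole group. Hence, if $\ell$ is not exceptional, then $G_{\ell^\infty}\supseteq\Sp_{2g}(\Z_\ell)$, and $G_{\ell^\infty}=\GSp_{2g}(\Z_\ell)$ if $\ell$ is also unramified in $K$.
\end{lemma}
\begin{proof}
The first assertion is Lemma 1 of Serre's letter to Vign\'eras \cite{Se86}. Apply it to the closed commutator subgroup of $G_{\ell^\infty}$. If $\ell$ is unramified in $K$, the cyclotomic character is surjective.
\end{proof}

\subsection{Frobenius elements and their eigenvalues}\label{sec:frob}
Let $v$ be a place of good reduction. We denote by $a_i(v)\in\Z$ the $i$-th elementary symmetric function of the $2g$ eigenvalues of a Frobenius element $\Fr_v$. These eigenvalues have absolute value $q_v^{1/2}$.

Give the variable $X_i$ weight $i$. A nonzero $F\in\Z[X_1,\dots,X_g]$ has \textbf{weight} $k$ if $k$ is the largest weight of its monomials. It is \textbf{pure} if the weights of its monomials all have the same parity. For $F$ pure of weight $k$ we set
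\begin{equation}\label{eq:Fv}
F(v)=q_v^{k/2}\,F\left(a_1(v)q_v^{-1/2},\dots,a_g(v)q_v^{-g/2}\right).
\end{equation}
This is a polynomial with integer coefficients in $q_v$ and the $a_i(v)$. Thus $F(v)$ is an integer, and $|F(v)|\le c_Fq_v^{k/2}$ with $c_F$ depending only on $F$.

One such polynomial is needed in \S\ref{sec:adelic}. Write the weights of the standard representation of $\Sp_{2g}$ as $\epsilon_i$, for $i\in\{\pm1,\dots,\pm g\}$, with $\epsilon_{-i}=-\epsilon_i$. The set of roots is $\Phi=\{\epsilon_i-\epsilon_j:i\ne j\}$. Number the eigenvalues $\mu_i$ of an element $\gamma$ of $\GSp_{2g}$ so that $\mu_i\mu_{-i}=\nu(\gamma)$. Put $\gamma^{\epsilon_i-\epsilon_j}=\mu_i/\mu_j$ and
\[
\delta(\gamma)=\prod_{\substack{\alpha,\beta\in\Phi\cup\{0\}\\ \alpha\ne\beta}}(\gamma^\alpha-\gamma^\beta).
\]
On the maximal torus of $\Sp_{2g}$ this is a nonzero integral Laurent polynomial, invariant under the Weyl group and under $\gamma\mapsto-\gamma$. It is therefore a pure polynomial $F_0$ in the first $g$ elementary symmetric functions of the eigenvalues. For $v\nmid\ell$, the integer $F_0(v)$ equals $\delta(\rho_{\ell^\infty}(\Fr_v))$ times a power of $q_v$.

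\subsection{Places of small norm}\label{sec:cheb}

\begin{theorem}[{Liu \cite[Main theorem]{Liu}}]\label{thm:qrh}
The Dedekind zeta function of a number field has no zero with $\Re s>7/8$.
\end{theorem}

The method comes from \cite{OAI}, which treats finite-order Hecke $L$-functions over $\Q(\sqrt{-3})$. Cureton and Thorner \cite{CT} obtained the half-plane $\Re s>31/32$ for all number fields. We fix $\Theta\in[1/2,1)$ such that no Dedekind zeta function vanishes for $\Re s>\Theta$.

Chebotarev's theorem in the presence of a zero-free half-plane is worked out by Frei, Sofos and Widmer \cite{FSW}. We include the standard argument for the version we need.

\begin{lemma}\label{lem:cheb}
Let $L/K$ be a Galois extension of degree $n$, let $\Sigma$ be a finite set of finite places of $K$ containing those that ramify in $L$, and let $\sigma\in\Gal(L/K)$. There is a finite place $v\notin\Sigma$ whose Frobenius class contains $\sigma$ and such that
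\[
q_v\ll\mathcal D^{1/(1-\Theta)},\qquad\text{where}\quad
\mathcal D=n\Big(\log\Delta_K+\sum_{u\in\Sigma}\log q_u+[K:\Q]\log2n\Big).
\]
\end{lemma}
\begin{proof}
By \cite[Proposition 5]{Se81} we have $\log\Delta_L+[L:\Q]\ll\mathcal D$. Let $E$ be the fixed field of $\sigma$. View each character $\psi$ of $\Gal(L/E)$ as a primitive Hecke character of $E$, of conductor $\mathfrak f_\psi$, and put $\mathcal D_\psi=\log(\Delta_EN\mathfrak f_\psi)+[E:\Q]$. The conductor--discriminant formula gives $\sum_\psi\mathcal D_\psi\ll\mathcal D$. As $\zeta_L(s)=\prod_\psi L(s,\psi)$, no $L(s,\psi)$ vanishes for $\Re s>\Theta$.

Fix a smooth function $w\ge0$ of integral $1$ with compact support in $(1/2,1)$. By \cite[\S\S5--6]{LO}, $L(s,\psi)$ has $O(\mathcal D_\psi\log(|t|+2))$ zeros with $\Re s\ge0$ and $|\Im s-t|\le1$, and $L'/L$ satisfies the same bound at $-1/2+it$. Mellin inversion and a shift to $\Re s=-1/2$ give, for $x\ge2$,
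\[
\sum_{\mathfrak P,\,j\ge1}\psi(\mathfrak P)^j\log N\mathfrak P\cdot w(N\mathfrak P^j/x)=\mathbf 1_{\psi=1}\,x+O(x^\Theta\mathcal D_\psi).
\]
Multiply by $\overline{\psi(\sigma)}$ and sum over $\psi$. The right side becomes $x+O(x^\Theta\mathcal D)$.

On the left, each $\mathfrak P$ contributes for at most one $j$. So the primes above $\Sigma$ contribute $O(\mathcal D)$, and those of residue characteristic at most $\sqrt x$ contribute $O([L:\Q]\sqrt x)$. If $x$ is a large enough multiple of $\mathcal D^{1/(1-\Theta)}$, some other prime $\mathfrak P$ must contribute. It has prime norm at most $x$ and Frobenius $\sigma$. Take for $v$ the place of $K$ below it.
\end{proof}

\section{Subgroups of \texorpdfstring{$\GSp_{2g}(\F_\ell)$}{finite symplectic groups}}\label{sec:groups}
We do not need the full list of maximal subgroups. The following finite set describes the eigenvalues that can occur.

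\begin{definition}\label{def:R}
Let $\mathcal R_g$ be the set of the following complex representations of dimension $2g$:
\begin{enumerate}
\item[(a)] $\C^{2a}\otimes\C^b$ for the group $\Sp_{2a}\times\SO_b$, where $ab=g$ and $b\ge3$;
\item[(b)] the irreducible symplectic representations of simply connected simple groups, other than the standard representation of $\Sp_{2g}$.
\end{enumerate}
For $V\in\mathcal R_g$, let $r$ be the rank of the group. We identify a maximal torus with $T=\mathbb G_m^r$, regarded as a torus over $\Z$, and write $\chi_1,\dots,\chi_{2g}$ for the weights of $V$.
\end{definition}

\begin{lemma}\label{lem:rank}
In case (b) we have $r\le g/2$, and $r/g^{1/3}$ is bounded by an absolute constant.
\end{lemma}
\begin{proof}
This is clear for $r=1$, so let $r\ge2$. The highest weight of $V$ involves a symplectic fundamental weight \cite[VIII, \S7.5 and Tables 1, 2]{Bou}. Outside type $C_r$, Weyl's dimension formula then leaves the following cases:
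\[
\begin{array}{c|cccc}
\text{type}&A_r,\ r\ge5\text{ odd}&B_r,\ r\ge5&D_r,\ r\ge6&E_7\\ \hline
\dim V\text{ is at least}&\binom{r+1}{(r+1)/2}&2^r&2^{r-1}&56
\end{array}
\]
In type $C_r$ the highest weight is a partition of odd size at least $3$. The weights of $V$ include its Weyl orbit, which has at least $2r$ elements, and the $2r$ weights of the standard representation. They also include the $8\binom r3$ weights $\pm\epsilon_i\pm\epsilon_j\pm\epsilon_k$. Both assertions follow in every case.
\end{proof}

\begin{proposition}\label{prop:groups}
There is a constant $J=J(g)$ with the following property. Let $\ell>J$, and let $\Gamma\subseteq\GSp_{2g}(\F_\ell)$ be a subgroup that does not contain $\Sp_{2g}(\F_\ell)$. Suppose that every subgroup of $\Gamma$ of index at most $J$ is absolutely irreducible. Then there are $V\in\mathcal R_g$ and a normal subgroup $\Gamma_1$ of index at most $J$ such that each $\gamma\in\Gamma_1$ has eigenvalues
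\begin{equation}\label{eq:shape}
z\chi_1(t),\dots,z\chi_{2g}(t)\qquad\text{for some }t\in T(\Fb)\text{ and }z\in\Fb^\times\text{ with }z^2=\nu(\gamma).
\end{equation}
\end{proposition}
\begin{proof}
By Larsen and Pink \cite[Theorem 0.2]{LP}, $\Gamma$ has normal subgroups $\Gamma_3\subseteq\Gamma_2\subseteq\Gamma_1$ such that $[\Gamma:\Gamma_1]$ is bounded in terms of $g$, $\Gamma_1/\Gamma_2$ is a product of simple groups of Lie type in characteristic $\ell$, $\Gamma_2/\Gamma_3$ is abelian of order prime to $\ell$, and $\Gamma_3$ is an $\ell$-group. We take $J$ larger than this bound and than $2g$.

Irreducibility gives $\Gamma_3=1$. The stabiliser of an eigenspace of $\Gamma_2$ has index at most $2g$, so $\Gamma_2$ consists of scalars. Hence $\Fb^{2g}$ is an irreducible projective representation of $\Gamma_1/\Gamma_2$.

As $\ell\ge5$, the universal central extension $\widetilde\Gamma$ of $\Gamma_1/\Gamma_2$ is a product of groups $\mathbf G_j(\F_{q_j})$, with $\mathbf G_j$ simply connected and absolutely simple \cite{St81}. The projective representation lifts to a representation $\rho$ of $\widetilde\Gamma$. Since $\widetilde\Gamma$ is perfect,
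\[
\rho(\widetilde\Gamma)=[\Gamma_1,\Gamma_1]\subseteq\Sp_{2g}(\F_\ell).
\]
Each $\gamma\in\Gamma_1$ is thus $z\rho(x)$ with $x\in\widetilde\Gamma$ and $z^2=\nu(\gamma)$.

By Steinberg's restriction and tensor product theorems \cite{St63}, $\rho$ is in a unique way a tensor product of Frobenius twists of nontrivial irreducible $\mathbf G_j$-modules with $\ell$-restricted highest weights. By uniqueness, each factor is self-dual. The product of their invariant forms is alternating, so one factor $V'$ is symplectic and the product $V''$ of the others is orthogonal.

Suppose that there are at least two factors. The perfect group $\widetilde\Gamma$ maps nontrivially to $\SO(V'')$, so $\dim V''\ge3$. Then \eqref{eq:shape} holds with $V$ as in (a).

Suppose that there is one factor, a twist of the module $L(\lambda)$ of a group $\mathbf G$. The rank of $\mathbf G$ is at most $g$. Since $\lambda$ is restricted, restriction to the subgroups $\SL_2$ of the simple roots shows that its coordinates in the basis of fundamental weights are less than $2g$. So there are finitely many possibilities for the type and for $\lambda$. After enlarging $J$, the module $L(\lambda)$ is the reduction of the complex irreducible representation $V$ of highest weight $\lambda$, and $V$ is symplectic. If $V$ were the standard representation of $\Sp_{2g}$, comparing orders would give $\rho(\widetilde\Gamma)=\Sp_{2g}(\F_\ell)$, which is excluded. Thus $V$ is as in (b). A Frobenius twist only replaces $t$ by a power of $t$, so \eqref{eq:shape} holds.
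\end{proof}

We fix $J$. A prime $\ell$ is \textbf{of the first kind} if some subgroup of $G_\ell$ of index at most $J$ is not absolutely irreducible. This includes all $\ell\mid\deg\varphi$, because $\ker\varphi\cap A[\ell]$ is then a proper nonzero submodule. The other exceptional primes $\ell>J$ are \textbf{of the second kind}, and Proposition \ref{prop:groups} applies to their images $G_\ell$.

\section{Reducible, imprimitive, field extension and constant cases}\label{sec:red}
We bound all primes of the first kind together. The next proposition is essentially the argument of \cite{GR23}; we give the proof in order to have the statement in this form.

\begin{proposition}\label{prop:order}
For $N\ge1$, let $R_N\subseteq\End(A[N])$ be the subring generated by the image of Galois, and let $I_N$ be its index. Then $I_N\ll H(A/K)^{2g^2}$.
\end{proposition}
\begin{proof}
Write $H=H(A/K)$, $d=[K:\Q]$ and $n=2g^2$, and note that $d\log2H\ll H$. Embed $\Kb$ in $\C$. Let $\mathcal L$ be an ample line bundle on $A$ that induces $2\varphi$. Put $\Lambda_0=h^0(A,\mathcal L)$, so that $\log\Lambda_0\ll\log2H$.

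The period lattice of $A$ has covolume $\Lambda_0$, so it has a basis $\omega_1,\dots,\omega_{2g}$ with $\prod_i\|\omega_i\|\ll\Lambda_0$. As $A_\C$ is simple, Theorem \ref{thm:period} gives $\|\omega_i\|^2\gg\Lambda_0^{1/g}/H$ for all $i$. Put $\mu=\max_i\|\omega_i\|^2$ and $n_i=\lceil\mu/\|\omega_i\|^2\rceil$. The two estimates give $n_i\ll H^{2g}$. On $A^{2g}$, the bundle $\mathcal L'=\boxtimes_i\mathcal L^{n_i}$ and the period $\omega=(\omega_1,\dots,\omega_{2g})$ satisfy
\[
h^0(\mathcal L')=\Lambda_0^{2g}\prod_in_i^g\gg\mu^n,\qquad \log h^0(\mathcal L')\ll\log2H,\qquad\|\omega\|_{\mathcal L'}^2\le4g\mu.
\]
A proper abelian subvariety of $A_\C^{2g}$ is killed by a nonzero homomorphism to $A_\C$, and such a homomorphism is an integral linear form. Hence $\omega$ is not tangent to a proper abelian subvariety.

Let $x\in A[N]^{2g}$ be the image of $\omega/N$. The map $f\mapsto fx$ is a bijection $\End(A[N])\to A[N]^{2g}$, so $R_Nx$ is a Galois-stable subgroup of index $I_N$. Put $B=A^{2g}/R_Nx$. Multiplication by $N$ induces a $K$-isogeny $\psi:B\to A^{2g}$ of degree $I_N$. Since $x$ vanishes in $B$, the vector $\omega$ is the image under $\psi$ of a period of $B$. Moreover
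\[
h^0(\psi^*\mathcal L')=I_N\,h^0(\mathcal L'),\qquad h(B)\le2g\,h(A)+\tfrac12\log I_N.
\]
Theorem \ref{thm:period} for $(B,\psi^*\mathcal L')$ gives $I_N^{1/n}\ll H+d\log I_N$. It follows that $I_N^{1/n}\ll H+d\log2d\ll H$.
\end{proof}

\begin{corollary}\label{cor:first}
If $P_1$ is a product of distinct primes of the first kind, then $P_1\ll M(A/K)^{g+1}$.
\end{corollary}
\begin{proof}
Let $t$ be the number of prime factors of $P_1$. There is an extension $K'/K$ of degree at most $J^t$ over which $A[\ell]\otimes\Fb$ is reducible for every $\ell\mid P_1$. A subalgebra of $\Mat_{2g}(\Fb)$ that preserves a proper nonzero subspace has codimension at least $2g-1$. Proposition \ref{prop:order} over $K'$ therefore gives
\[
P_1^{2g-1}\ll\left(J^{2t}M(A/K)\right)^{2g^2}.
\]
Finally, $J^t\ll P_1^\eps$ and $2g^2/(2g-1)<g+1$.
\end{proof}

\section{The tensor product and Lie type cases}\label{sec:tensor}
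Fix $V\in\mathcal R_g$. Let $e:T\to\mathbb A^g$ be the morphism over $\Z$ given by the first $g$ elementary symmetric functions of $\chi_1,\dots,\chi_{2g}$. Over $\C$ it has finite fibres, so the closure $Z_V$ of $e(T(\C))$ is irreducible of dimension $r$. We find an auxiliary polynomial by counting parameters, as is usual in transcendence theory.

\begin{proposition}\label{prop:aux}
There are an integer $m\ge1$ and a pure polynomial $F\in\Z[X_1,\dots,X_g]$ of weight $k<32gm$ whose partial derivatives of order less than $m$ all vanish on $Z_V$. If $g$ exceeds an absolute constant, one can take $k<3gm$.
\end{proposition}
\begin{proof}
Let $\mathcal V_k$ be the space of polynomials in $\Q[X_1,\dots,X_g]$ of weight at most $k$. As $k\to\infty$ we have $\dim\mathcal V_k\sim k^g/g!^2$.

\smallskip\noindent\emph{Restriction to $Z_V$.} For $F\in\mathcal V_k$, the function $F\circ e$ is a Weyl-invariant combination of weights of the $V^{\otimes j}$ with $j\le k$. We show that these functions span a space of dimension at most $(\beta+o(1))k^r$, for an explicit $\beta$.

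In case (a), put $b'=\lfloor b/2\rfloor$, so that $r=a+b'$. Then $F\circ e$ is a Laurent polynomial in two groups of $a$ and $b'$ variables, invariant under permutations and inversions within each group. It is determined by its coefficients at pairs of partitions of size at most $k$, with at most $a$ and $b'$ parts. So we may take $\beta=(a!\,b'!)^{-2}$. When $b$ is even the two sizes have the same parity, and we take half of this value.

In case (b), let $\rho^\vee_2=\sum_in_i\alpha_i^\vee$ be the sum of the positive coroots. The tables of \cite{Bou} show that $n_i\ge i(r+1-i)$, so $\prod_in_i\ge r!^2$. Since $\rho_2^\vee$ is the cocharacter of a principal $\SL_2$, we have $\langle\chi_j,\rho_2^\vee\rangle\le2g-1$ for all $j$. A dominant weight $\sum_i\lambda_i\varpi_i$ that occurs in $F\circ e$ thus satisfies $\sum_in_i\lambda_i\le(2g-1)k$. So we may take $\beta=(2g-1)^r/r!^3$.

\smallskip\noindent\emph{Vanishing conditions.} Put $s=g-r\ge1$. Near a smooth point, $Z_V$ is the graph $X''=\phi(X')$ of an analytic map, where $X''$ consists of $s$ of the variables and $X'$ of the others. Suppose that the derivatives of $F$ of order less than $m$ in the variables $X''$ vanish on $Z_V$. By Taylor's formula, $F$ lies locally in the $m$-th power of the ideal $(X''-\phi(X'))$. Hence all its derivatives of order less than $m$ vanish on $Z_V$.

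Differentiation preserves $\mathcal V_k$, so we are imposing at most $\binom{m+s-1}{s}(\beta+o(1))k^r$ rational linear conditions. Define $\tau>0$ by
\[
\tau^s=g!^2\beta/s!\,.
\]
For any $\tau'>\tau$ and all large $m$, there is a nonzero solution $F\in\mathcal V_k$ with $k=\lfloor\tau'm\rfloor$. We clear denominators.

Some element of $T(\C)$ acts on $V$ as $-1$: take $(-1,1)$ in case (a) and $\rho_2^\vee(-1)$ in case (b). So $Z_V$ is stable under $X_i\mapsto(-1)^iX_i$. The parts of $F$ of even and odd weight therefore both vanish to order $m$, and we replace $F$ by a nonzero one.

\smallskip\noindent\emph{The size of $\tau$.} It remains to show that $\tau<32g$, and that $\tau<3g$ for large $g$.

In case (b) we have $r\le s$ by Lemma \ref{lem:rank}. Hence $\binom gr\le4^s$ and
\[
\tau^s=\binom gr^2s!\,\frac{(2g-1)^r}{r!}\le16^s(2g-1)^s.
\]
As $r/g^{1/3}$ is bounded, the same formula gives $\tau\sim g/\mathrm e$ for $g\to\infty$.

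In case (a) we have $\tau^s\le C^2s!$ with $C=g!/(a!\,b'!\,s!)$. We use $s!^{1/s}\le(s+1)/2$.
\begin{itemize}
\item If $a=1$ and $g=3$ or $4$, then $\tau=36$ or $72$ respectively.
\item If $a=1$ and $g\ge5$, then $s=\lceil g/2\rceil-1\ge2$ and $C\le2^{g-2}g\le4^s(2s+2)$. Since $(2s+2)^{2/s}\le6$, we get $\tau\le48(s+1)\le24(g+1)$.
\item If $a\ge2$, then $g\ge6$ and $s\ge g/2$. From $C\le3^g$ we get $\tau\le9^{g/s}(s+1)/2$. This is decreasing in $s$ for $s\le g$, so $\tau\le81(g+2)/4\le27g$.
\end{itemize}
Thus $\tau<32g$ always. Finally, $\min(a,b')\le\sqrt g$ gives $C\le2^gg^{\sqrt g}$. As $s\ge g/2-1$, and $4^{g/s}s$ is decreasing for $s\le g$, we obtain for $g\to\infty$
\[
\tau\le(1+o(1))\,4^{g/s}s/\mathrm e\le(8/\mathrm e+o(1))\,g.
\]
Since $8/\mathrm e<3$, the proof is complete.
\end{proof}

For each $V\in\mathcal R_g$ we fix such a polynomial $F_V$, with its integers $k_V$ and $m_V$. These data depend only on $g$.

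\begin{lemma}\label{lem:div}
Let $\ell\nmid2\deg\varphi$ be a prime and $v\nmid\ell$ a place of good reduction. If the eigenvalues of $\rho_\ell(\Fr_v)$ have the form \eqref{eq:shape}, then $\ell^{m_V}$ divides $F_V(v)$.
\end{lemma}
\begin{proof}
Let $W$ be the ring of Witt vectors of $\Fb$. Lift $t$ to $\tilde t\in T(W)$, and lift $z$ to a square root $\tilde z\in W$ of $q_v$. The point $y=(a_i(v)\tilde z^{-i})_{1\le i\le g}$ is congruent to $e(\tilde t)$ modulo $\ell$. The Taylor expansion of $F_V$ at $e(\tilde t)$ has coefficients in $W$. It has no terms of degree less than $m_V$, because the corresponding derivatives of $F_V$, composed with $e$, are zero as Laurent polynomials. Hence $F_V(v)=\tilde z^{k_V}F_V(y)$ lies in $\ell^{m_V}W\cap\Z$.
\end{proof}

\section{Descent to a field of small discriminant}\label{sec:descent}
Lemma \ref{lem:cheb} leads to bounds in terms of
\[
M^*(A/K)=M(A/K)+\log\Delta_K+\sum_{u\text{ of bad reduction}}\log q_u.
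\]
The last two terms can be removed by changing the model of $A$.

\begin{proposition}\label{prop:descent}
There are an extension $K_1/K$ with $[K_1:K]\ll1$, a subfield $K_0\subseteq K_1$ and an abelian variety $A_0/K_0$ such that $A_0$ and $A$ are isomorphic over $K_1$ and $M^*(A_0/K_0)\ll M(A/K)$.
\end{proposition}
\begin{proof}
By Zarhin's trick, $B=(A\times A^\vee)^4$ has a principal polarisation over $K$, and $h(B)=8h(A)$. Let $K_1=K(B[12])$. Let $\mathcal A$ be the fine moduli scheme over $\Q$ of principally polarised abelian varieties of dimension $8g$ with full level $12$ structure. Embed it in projective space by modular forms of a fixed weight. A level structure on $B$ gives a point $x\in\mathcal A(K_1)$. We put $K_0=\Q(x)$ and $d_0=[K_0:\Q]\ll[K:\Q]$.

Faltings's comparison of heights \cite[\S3]{Fal} bounds the absolute logarithmic Weil height of $x$ by $h(x)\ll\max(1,h(A))$. Silverman's inequality \cite[Theorem 2]{Silm} then gives
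\[
\log\Delta_{K_0}\le d_0\log d_0+2d_0(d_0-1)h(x)\ll M(A/K).
\]

The universal family provides a model $B_0/K_0$ of $B_{K_1}$ with rational $12$-torsion. So $B_0$ is semistable \cite[Expos\'e IX, Proposition 4.7]{SGA}, and all its endomorphisms are defined over $K_0$ \cite[Theorem 2.4]{Silb}. In particular, the projector of $B_{K_1}$ onto its first factor descends to $B_0$. Let $A_0$ be its image.

For a semistable abelian variety over a field of degree $d_0$, the sum of $\log q_u$ over the places of bad reduction is $\ll d_0\max(1,h)$, where $h$ is its Faltings height \cite[Theorem 1.1]{Paz}. This applies to $A_0$ and completes the proof.
\end{proof}

\section{Proof of the main theorem}\label{sec:proof}
Assume that $A/K$ has big monodromy. Let $P$ be the product of its finitely many exceptional primes, and $Q$ the product of the primes dividing $(2g)!\,P$. For each prime $\ell$ of the second kind, choose a normal subgroup $\Gamma_{1,\ell}\subseteq G_\ell$ and an element of $\mathcal R_g$ as in Proposition \ref{prop:groups}. Let $P_V$ be the product of the primes for which the chosen element is $V$.

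\begin{proposition}\label{prop:place}
Write $M^*=M^*(A/K)$. We have $P\ll(M^*)^{O(1)}$. There is a place $v\nmid Q$ of good reduction such that $F_0(v)\ne0$ and
\[
q_v\ll(M^*)^{1/(1-\Theta)+\eps},\qquad P_V\ll q_v^{k_V/(2m_V)}\quad\text{for all }V\in\mathcal R_g.
\]
\end{proposition}
\begin{proof}
Let $K'$ be the compositum of the fixed fields of the groups $\Gamma_{1,\ell}$. Then $K'/K$ is Galois, and its group embeds in a product of groups of order at most $J$, one for each prime of the second kind. So $[K':K]\ll P^\eps$, and $[K':K]$ has no prime factor greater than $J$.

Put $F=F_0\prod_VF_V$. For all primes $p$ above a bound depending only on $g$, this polynomial takes a nonzero value on $\F_p^g$. Let $p$ be the least such prime with $p>J$ and $p\nmid P$. Chebyshev's estimate gives $p\ll\log2P$. Every monic reciprocal polynomial of degree $2g$ is the characteristic polynomial of a symplectic matrix. Hence there is $\sigma_p\in\Sp_{2g}(\F_p)$ such that $F$ does not vanish at the first $g$ elementary symmetric functions of its eigenvalues.

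The image of $\Gal(\Kb/K')$ in $G_p$ is normal of index prime to $p$. It therefore contains the elements of order $p$, which generate $\Sp_{2g}(\F_p)$. So, for $L=K'(A[p])$, there is $\sigma\in\Gal(L/K)$ that fixes $K'$ and acts on $A[p]$ as $\sigma_p$. We have $[L:K]\le[K':K]p^{4g^2}\ll P^\eps$.

Apply Lemma \ref{lem:cheb}, with $\Sigma$ the set of places that divide $pQ$ or are of bad reduction. We obtain a place $v\notin\Sigma$ with
\begin{equation}\label{eq:qv}
q_v\ll(M^*P^\eps)^{1/(1-\Theta)}.
\end{equation}
Since $\rho_p(\Fr_v)$ is conjugate to $\sigma_p$, we have $q_v\equiv1\pmod p$. By \eqref{eq:Fv}, the integers $F_0(v)$ and $F_V(v)$ are nonzero modulo $p$, hence nonzero.

The place $v$ splits completely in $K'$, so $\rho_\ell(\Fr_v)\in\Gamma_{1,\ell}$ for every $\ell$ of the second kind. Lemma \ref{lem:div} gives
\[
P_V^{m_V}\le|F_V(v)|\ll q_v^{k_V/2}.
\]
Together with Corollary \ref{cor:first}, this yields
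\[
P\ll(M^*)^{g+1}\prod_VP_V\ll(M^*)^{g+1}(M^*P^\eps)^{16g\,\#\mathcal R_g/(1-\Theta)}.
\]
Choosing $\eps$ small in terms of $g$ and $\Theta$, we get $P\ll(M^*)^{O(1)}$. Inserting this in \eqref{eq:qv} gives the bound on $q_v$.
\end{proof}

\begin{theorem}\label{thm:precise}
Let $\kappa\ge g+1$ satisfy $\kappa>k_V/(2m_V(1-\Theta))$ for all $V\in\mathcal R_g$. There is a constant $c$, depending only on $g$, $\Theta$ and $\kappa$, such that every exceptional prime of a $g$-dimensional $A/K$ with big monodromy is at most $c\,M(A/K)^\kappa$.
\end{theorem}
\begin{proof}
A subgroup of $\Sp_{2g}(\F_\ell)$ of index less than $\ell$ is the whole group, since the elements of order $\ell$ act trivially on its cosets. So a prime that is not exceptional stays so over any extension of degree less than $\ell$.

Take $K_1$ and $A_0/K_0$ as in Proposition \ref{prop:descent}. Then $A_{K_1}$ has big monodromy, and hence so does $A_0/K_0$. By Corollary \ref{cor:first} and Proposition \ref{prop:place}, every exceptional prime of $A_0/K_0$ is
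\[
\ll M^*(A_0/K_0)^\kappa\ll M(A/K)^\kappa.
\]
We also have $[K_1:K_0]\ll[K:\Q]$. A prime above both bounds is not exceptional for $A_{K_1}$, and so it is not exceptional for $A/K$.
\end{proof}

By Proposition \ref{prop:aux} we may take $\kappa=16g/(1-\Theta)$ for every $g$, and $\kappa=3g/(2(1-\Theta))$ for large $g$. For $\Theta=7/8$ these values are $128g$ and $12g$. Theorem \ref{thm:main} now follows from Lemma \ref{lem:lift}.

\section{The adelic index}\label{sec:adelic}
As in the case of elliptic curves \cite{Lo15}, we study the exceptional primes through integral Lie algebras. A Frobenius element separates the root spaces, and Proposition \ref{prop:order} shows that enough of them occur.

\begin{lemma}\label{lem:local}
Let $\ell$ be any prime. Let $U$ be a closed subgroup of $\Sp_{2g}(\Z_\ell)$ that is contained in $1+2\ell\Mat_{2g}(\Z_\ell)$ and normalised by some $\gamma\in\GSp_{2g}(\Z_\ell)$. Let $\eta\in\Z_\ell$ be nonzero and divisible by each of $2\ell$, $(2g^2+g)!$ and $\delta(\gamma)$. Suppose that $\eta\Mat_{2g}(\Z_\ell)\subseteq\Z_\ell[U]$. Then the closed commutator subgroup of $U$ contains every element of $\Sp_{2g}(\Z_\ell)$ congruent to $1$ modulo $\eta^{192g+23}$.
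\end{lemma}
\begin{proof}
Let $\mathfrak g=\mathfrak{sp}_{2g}(\Z_\ell)$, of rank $D=2g^2+g$. Let $O$ be the ring of integers of a finite extension of $\Q_\ell$ that contains the eigenvalues $\mu_i$ of $\gamma$. Let $\mathfrak u\subseteq\mathfrak g\otimes O$ be the $O$-span of $\log U$. It is stable under $\Ad\gamma$ and $\Ad U$.

\smallskip\noindent\emph{Brackets.} For $u\in U$, the operator $y=\Ad u-1$ on $\mathfrak g$ vanishes modulo $\ell$. By Cayley--Hamilton, $y^D\in\ell\Z_\ell[y]$. Since $v_\ell(k)\le\lfloor k/D\rfloor+v_\ell(D!)$ for all $k\ge1$, we have $D!\log(1+y)\in\Z_\ell[y]$. As $\log(1+y)=\operatorname{ad}(\log u)$, it follows that
\begin{equation}\label{eq:bracket}
\eta[\mathfrak u,\mathfrak u]\subseteq\mathfrak u.
\end{equation}

\smallskip\noindent\emph{An eigenbasis.} Because $\delta(\gamma)\mid\eta$, the $\mu_i$ are distinct and $\eta$ times each eigenprojector of $\gamma$ is integral. So primitive eigenvectors $e_i\in O^{2g}$ span a lattice containing $\eta O^{2g}$. The symplectic form is unimodular and $\langle e_i,e_j\rangle=0$ for $j\ne-i$, so $\langle e_i,e_{-i}\rangle$ divides $\eta$. For $i>0$, rescale $e_{-i}$ so that $\langle e_i,e_{-i}\rangle=\eta$. The lattice $\Lambda=\bigoplus_iOe_i$ then lies between $\eta^2O^{2g}$ and $O^{2g}$. Hence
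\begin{equation}\label{eq:lattice}
\eta^2\End(\Lambda)\subseteq\Mat_{2g}(O),\qquad\eta^2\Mat_{2g}(O)\subseteq\End(\Lambda).
\end{equation}
We write $x_{ij}$ for the entries of $x$ in the basis $(e_i)$, and $E_\alpha$ for the standard root vectors in this basis. For $\alpha=\epsilon_i-\epsilon_j$, the projection of $x\in\mathfrak u$ to the root space of $\alpha$ is $\pm x_{ij}E_\alpha$. This projector, multiplied by $\eta$, lies in $O[\Ad\gamma]$. Thus $\eta x_{ij}E_\alpha\in\mathfrak u$.

\smallskip\noindent\emph{Root vectors.} Draw an arrow $j\to i$ when $\eta^6E_{\epsilon_i-\epsilon_j}\in\mathfrak u$. We claim that an arrow leaves every nonempty proper set $\mathcal I$ of indices. If not, then $x_{ij}\in\eta^5O$ for all $x\in\log U$, $j\in\mathcal I$ and $i\notin\mathcal I$. Let $W$ be the saturation in $O^{2g}$ of the span of the $e_j$ with $j\in\mathcal I$. By \eqref{eq:lattice}, the integral matrix $x/(2\ell)$ preserves $W+\eta^2O^{2g}$. So does $\exp x$, which lies in $\Z_\ell[x/(2\ell)]$. By hypothesis, $\eta\Mat_{2g}(O)$ then preserves it too, giving $\eta O^{2g}\subseteq W+\eta^2O^{2g}$. This is impossible, as $O^{2g}/W$ is free and nonzero and $\eta$ is not a unit.

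Any two distinct indices are therefore joined by a directed path without repeated vertices. For distinct $i,j,k$ we have
\[
[E_{\epsilon_k-\epsilon_i},E_{\epsilon_i-\epsilon_j}]=N E_{\epsilon_k-\epsilon_j}\qquad\text{with }N\in\{\pm1,\pm2\}.
\]
By \eqref{eq:bracket}, each step along a path costs at most a factor $\eta^8$. So $\eta^{16g}E_\alpha\in\mathfrak u$ for every root $\alpha$. The brackets $[E_\alpha,E_{-\alpha}]$ span the diagonal part of $\mathfrak{sp}(\Lambda)$, so \eqref{eq:bracket} and \eqref{eq:lattice} give $\eta^{32g+3}\mathfrak g\subseteq\mathfrak u$. Since $O$ is faithfully flat over $\Z_\ell$, the same inclusion holds for the $\Z_\ell$-span of $\log U$. Now $[\mathfrak g,\mathfrak g]\supseteq2\mathfrak g$. Hence the brackets of elements of $\log U$ span a $\Z_\ell$-module containing $\ell^n\mathfrak g$, where $n=(64g+7)v_\ell(\eta)$.

\smallskip\noindent\emph{Return to the group.} Given $Y\in\mathfrak g$, write $\ell^nY=\sum_ks_k[x_k,y_k]$ with $s_k\in\Z_\ell$ and $x_k,y_k\in\log U$. Let $a,b>n$ be integers. The elements $\exp(\ell^as_kx_k)$ and $\exp(\ell^by_k)$ lie in $U$. Their commutator is congruent to $1+\ell^{a+b}s_k[x_k,y_k]$ modulo $\ell^{a+b+\min(a,b)}$. So the product of these commutators is congruent to $1+\ell^jY$ modulo $\ell^{j+1}$, where $j=a+b+n$. Every $j\ge3n+2$ arises in this way. By successive approximation, the closed commutator subgroup contains the principal congruence subgroup of level $\ell^{3n+2}$. This level divides $\eta^{192g+23}$.
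\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:adelic}]
In the notation of Proposition \ref{prop:descent}, $A_0$ is principally polarised and has big monodromy. The index for $A/K$ is at most $[K_1:K_0]$ times the index for $A_0/K_0$. So it suffices to bound the index by $O((M^*)^{O(1)})$, where $M^*=M^*(A/K)$. Let $G$ be the adelic image, and take $Q$ and $v$ as in Proposition \ref{prop:place}. Then $Q$ and $|F_0(v)|$ are $\ll(M^*)^{O(1)}$.

First let $\ell\nmid Q$, so that $\ell>2g$ and $\ell$ is not exceptional. Let $S$ be an $\ell$-Sylow subgroup of $G$. For $\ell'\ne\ell$, its image in $\GL_{2g}(\Z_{\ell'})$ is a finite $\ell$-group with a faithful representation of dimension less than $\ell$ in characteristic zero, so it is abelian. Its image in $G_\ell$ is an $\ell$-Sylow subgroup of $\Sp_{2g}(\F_\ell)$, which is not abelian. Taking commutators, we see that the intersection of $G$ with the factor $\Sp_{2g}(\Z_\ell)$ reduces to a noncentral normal subgroup of $\Sp_{2g}(\F_\ell)$, hence to the whole group. By Lemma \ref{lem:lift},
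\begin{equation}\label{eq:large}
G\supseteq\prod_{\ell\nmid Q}\Sp_{2g}(\Z_\ell).
\end{equation}

Next put $K''=K(A[4Q])$, so that $M(A/K'')\ll(M^*)^{O(1)}$. For $\ell\mid Q$, let $U_\ell$ be the $\ell$-adic image of $\Gal(\Kb/K'')$. It is normal in $G_{\ell^\infty}$ and contained in $1+4\ell\Mat_{2g}(\Z_\ell)$. Let $I$ be the largest of the indices $I_N$ for $A/K''$. Proposition \ref{prop:order} gives $I\ll(M^*)^{O(1)}$. Since $I_N\mid I_{N'}$ when $N\mid N'$, every $I_N$ divides $I$, and so $I\Mat_{2g}(\Z_\ell)\subseteq\Z_\ell[U_\ell]$.

Consider the group $\{\nu(u)^{-1/2}u:u\in U_\ell\}$, with square roots taken in $1+2\ell\Z_\ell$. It has the same span and the same commutators as $U_\ell$. We apply Lemma \ref{lem:local} to it, with
\[
\gamma=\rho_{\ell^\infty}(\Fr_v),\qquad\eta=(2g^2+g)!\,Q\,I\,|F_0(v)|\ll(M^*)^{O(1)}.
\]
Here $\delta(\gamma)$ divides $F_0(v)$ in $\Z_\ell$ because $v\nmid Q$.

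The $U_\ell$ are pro-$\ell$ groups for distinct primes, so $\Gal(\Kb/K'')$ surjects onto $\prod_{\ell\mid Q}U_\ell$. Taking closed commutator subgroups and using \eqref{eq:large}, we find that $G$ contains the principal congruence subgroup of $\Sp_{2g}(\widehat\Z)$ of level $\eta^{192g+23}$. Finally, $\nu(G)$ has index at most $[K:\Q]$ in $\widehat\Z^\times$. So the index of $G$ is at most $[K:\Q]\,\eta^{O(1)}$.
\end{proof}

\section{Examples}\label{sec:ex}
Theorem \ref{thm:precise} holds for any choice of pure polynomials $F_V$ vanishing to order $m_V$ on $Z_V$. In low dimension one can write down good ones. Let $x_1^{\pm1},\dots,x_g^{\pm1}$ be the eigenvalues of a symplectic matrix, and put $u_i=x_i+x_i^{-1}$. A symmetric polynomial of degree $k$ in the $u_i$ is a polynomial of weight $k$ in the $X_i$. We take $\Theta=7/8$ and $m_V=1$.

For $g=2$, Lemma \ref{lem:rank} shows that $\mathcal R_2$ contains only the third symmetric power of the standard representation of $\SL_2$. The even polynomial
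\[
(u_1^3-3u_1-u_2)(u_2^3-3u_2-u_1)
\]
has degree $6$ and vanishes on $Z_V$. So for every abelian surface with $\End_{\Kb}(A)=\Z$, the exceptional primes are $\ll M(A/K)^{24+\eps}$, whatever the reduction of $A$ above them.

For $g=3$, the set $\mathcal R_3$ consists of $\C^2\otimes\C^3$ and the fifth symmetric power for $\SL_2$. In both cases the eigenvalues can be numbered so that $x_1^2=x_2x_3$. This implies
\[
(u_1^2-2)^2+u_2^2+u_3^2-(u_1^2-2)u_2u_3-4=0.
\]
The product of the three cyclic permutations of the left side is symmetric and even of degree $12$. So for every abelian threefold with $\End_{\Kb}(A)=\Z$, the exceptional primes are $\ll M(A/K)^{48+\eps}$.

\begin{thebibliography}{GR23}
\bibitem[BL]{BL} M. Bisatt and D. Lombardo, \emph{Explicit open image theorems for abelian varieties with trivial endomorphism ring}, arXiv:1508.01293.
\bibitem[Bou]{Bou} N. Bourbaki, \emph{Groupes et alg\`ebres de Lie}, Chapitres IV--VI and VII--VIII, Hermann, 1968 and 1975.
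\bibitem[CT26]{CT} Cureton and Thorner, preprint, 2026, Theorem 1.1; as quoted in \cite{Liu}.
\bibitem[Fal83]{Fal} G. Faltings, \emph{Endlichkeitss\"atze f\"ur abelsche Variet\"aten \"uber Zahlk\"orpern}, Invent. Math. 73 (1983).
\bibitem[FSW26]{FSW} C. Frei, E. Sofos and M. Widmer, \emph{Some applications of the quasi-Riemann hypothesis to class groups and small generators of number fields}, arXiv:2610.18491.
\bibitem[GR14]{GR14} \'E. Gaudron and G. R\'emond, \emph{Th\'eor\`eme des p\'eriodes et degr\'es minimaux d'isog\'enies}, Comment. Math. Helv. 89 (2014).
\bibitem[GR23]{GR23} \'E. Gaudron and G. R\'emond, \emph{Nouveaux th\'eor\`emes d'isog\'enies}, M\'em. Soc. Math. Fr. 176 (2023).
\bibitem[Hal11]{Hall} C. Hall, \emph{An open-image theorem for a general class of abelian varieties}, Bull. Lond. Math. Soc. 43 (2011).
\bibitem[LO77]{LO} J. C. Lagarias and A. M. Odlyzko, \emph{Effective versions of the Chebotarev density theorem}, in Algebraic Number Fields, Academic Press, 1977.
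\bibitem[LP11]{LP} M. Larsen and R. Pink, \emph{Finite subgroups of algebraic groups}, J. Amer. Math. Soc. 24 (2011).
\bibitem[Liu26]{Liu} B. Liu, \emph{Zero-free half-planes for Hecke $L$-functions over number fields and Quasi-Riemann Hypothesis}, arXiv:2610.26835.
\bibitem[Lom15]{Lo15} D. Lombardo, \emph{Bounds for Serre's open image theorem for elliptic curves over number fields}, Algebra Number Theory 9 (2015).
\bibitem[Lom16]{Lo16} D. Lombardo, \emph{Explicit surjectivity of Galois representations for abelian surfaces and $\GL_2$-varieties}, J. Algebra 460 (2016).
\bibitem[MW93]{MW} D. Masser and G. W\"ustholz, \emph{Galois properties of division fields of elliptic curves}, Bull. Lond. Math. Soc. 25 (1993).
\bibitem[Ope26]{OAI} OpenAI, \emph{The Quasi-Riemann Hypothesis: a zero-free half-plane $\Re s>7/8$}, preprint, github.com/openai/math, 2026.
\bibitem[Paz]{Paz} F. Pazuki, \emph{Heights, ranks and regulators of abelian varieties}, arXiv:1506.05165.
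\bibitem[Pin98]{Pink} R. Pink, \emph{$\ell$-adic algebraic monodromy groups, cocharacters, and the Mumford--Tate conjecture}, J. reine angew. Math. 495 (1998).
\bibitem[Ser81]{Se81} J.-P. Serre, \emph{Quelques applications du th\'eor\`eme de densit\'e de Chebotarev}, Publ. Math. IH\'ES 54 (1981).
\bibitem[Ser86]{Se86} J.-P. Serre, \emph{R\'esum\'e des cours de 1985--1986} and \emph{Lettre \`a Marie-France Vign\'eras}, in \OE uvres IV, Springer, 2000.
\bibitem[SGA7]{SGA} A. Grothendieck, \emph{Groupes de monodromie en g\'eom\'etrie alg\'ebrique I}, Lecture Notes in Math. 288, Springer, 1972.
\bibitem[Sil92]{Silb} A. Silverberg, \emph{Fields of definition for homomorphisms of abelian varieties}, J. Pure Appl. Algebra 77 (1992).
\bibitem[Sil84]{Silm} J. H. Silverman, \emph{Lower bounds for height functions}, Duke Math. J. 51 (1984).
\bibitem[Ste63]{St63} R. Steinberg, \emph{Representations of algebraic groups}, Nagoya Math. J. 22 (1963).
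\bibitem[Ste81]{St81} R. Steinberg, \emph{Generators, relations and coverings of algebraic groups II}, J. Algebra 71 (1981).
\bibitem[Zyw]{Zy} D. Zywina, \emph{An effective open image theorem for abelian varieties}, arXiv:1910.14171.
\end{thebibliography}

\end{document}
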